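# Global uniqueness in the Lorentzian Calderón problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose two smooth globally hyperbolic metrics agree outside a compact domain with connected complement, and their linear wave equations have the same Cauchy data on its boundary. We prove that the metrics are isometric. There is no smallness, curvature or analyticity assumption, and caustics are allowed. Matrix-valued lower order terms are determined at the same time, up to gauge. The result follows from a more general theorem: linear waves launched from a Cauchy surface and recorded near one worldline determine the spacetime between that surface and the observer's past light cone. We also solve the linear Kurylev–Lassas–Uhlmann problem and the Dirichlet-to-Neumann problem for spatially compact spacetimes that are ultrastatic at early times and arbitrary afterwards.

## 1. Introduction

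Spacetimes are smooth, connected and time-oriented, of dimension $d\ge3$ and signature $(-,+,\dots,+)$. Cauchy surfaces are smooth and spacelike, and $\Box_g=\operatorname{div}_g\nabla$.

Kurylev, Lassas and Uhlmann [KLU] showed that measurements for $\Box_gu+au^2=f$ near a timelike curve determine the conformal class of $g$ in a causal diamond. They used the nonlinearity as a tool, and stressed that the corresponding linear problems were unsolved. Recovering a time-dependent metric from linear waves is now called the *Lorentzian Calderón problem*.

### Previous results

* Time-independent metrics are determined by the boundary control method of Belishev and Kurylev [BK]. Eskin [E] treated coefficients that are analytic in time. These results rest on Tataru's unique continuation theorem [T], which fails for smooth time dependence [A].
* For smooth metrics the best results are due to Oksanen, Rakesh and Salo. They compare two globally hyperbolic, compactly supported perturbations of the Minkowski metric. They prove uniqueness when one metric is Minkowski [ORS1] or is $C^2$-close to it [ORS2]. More generally, [ORS2] allows one metric to carry enough global plane waves without caustics.
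* For a *known* metric, Alexakis, Feizmohammadi and Oksanen [AFO1, AFO2] determine a potential under curvature bounds and simplicity assumptions. Gomes and Oksanen [GO] extend this to connections. Filippas and Oksanen [FO] determine a potential when the domain is smoothly foliated by null cones.

### New results

A *wave operator* on $(M,g)$ is an operator $P=\Box_g+X^\mu\partial_\mu+q$ on $\mathbb C^N$-valued functions, with smooth matrix coefficients. An *equivalence* from $P_1$ on an open set $W_1$ to $P_2$ on an open set $W_2$ is a pair $(F,\theta)$. Here $F:W_1\to W_2$ is a diffeomorphism preserving time orientation, $\theta\in C^\infty(W_1;GL_N(\mathbb C))$, and for some function $c>0$,
$$F^*g_2=c\,g_1,\qquad P_1\mathcal F=c\,\mathcal FP_2,\qquad\text{where }\mathcal Fu=\theta\,(u\circ F).$$

Let $K$ be a compact domain with piecewise smooth Lipschitz boundary. As in [ORS2], the *Cauchy data* of $P$ on $\partial K$ are the set
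$$\{(u,\partial_\nu u)|_{\partial K}:u\in C^\infty(K),\ Pu=0\},$$
where $\nu$ is the normal for a fixed Riemannian metric.

**Theorem 1.** *Let $K\subset M$ be such a domain, with $M\setminus K$ connected. Let $g_1,g_2$ be globally hyperbolic metrics on $M$ that agree outside $K$.*

*(a) If $\Box_{g_1}$ and $\Box_{g_2}$ have the same Cauchy data on $\partial K$, then $g_1=F^*g_2$ for a diffeomorphism $F$ of $M$ that is the identity outside $K$.*

*(b) Let $P_j$ be wave operators for $g_j$ that agree outside $K$ and have the same Cauchy data on $\partial K$. Then they are related by an equivalence on $M$ that equals $(\mathrm{id},I)$ outside $K$. If $g_1=g_2$, then $F=\mathrm{id}$. If also $X_1=X_2$, then $q_1=q_2$.*

Here the time orientations are chosen to agree outside $K$. Part (a) removes both the smallness assumption and the Minkowski background from the Calderón theorem of [ORS2]. Part (b) needs no curvature bound or null cone foliation.

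The main theorem uses less data. For an open set $O\subset M$, put
$$\mathcal C(P,O)=\{u|_O:u\in C^\infty(M),\ Pu=0\},\qquad \widehat O=I^+(O)\cap I^-(O).$$

**Theorem 2.** *Let $P_j$ be wave operators on globally hyperbolic spacetimes $(M_j,g_j)$, $j=1,2$. Let $O_j\subset M_j$ be connected open sets containing Cauchy surfaces $\Sigma_j$. Let $\Phi:O_1\to O_2$ be a diffeomorphism preserving time orientation, with $\Phi(\Sigma_1)=\Sigma_2$ and $P_1\Phi^*=\Phi^*P_2$. If*
$$\mathcal C(P_1,O_1)=\Phi^*\mathcal C(P_2,O_2),$$
*then $(\Phi,I)$ extends to an equivalence $(F,\theta)$ from $\widehat O_1$ onto $\widehat O_2$. If $P_j=\Box_{g_j}$, then $F$ is an isometry.*

For example, $O$ may be an arbitrarily thin neighbourhood of $\Sigma\cup\mu$, where $\mu$ is a worldline starting on $\Sigma$. Then all of $I^+(\Sigma)\cap I^-(\mu)$ is determined.

The region $\widehat O$ is optimal, because a conformal change of $g$ supported away from its closure does not affect the data. Connectedness is also necessary. On $\mathbb R\times S^3$, all solutions of $(\Box-1)u=0$ are $2\pi$-periodic. So adding a potential supported in $\{0<t<1\}$, or adding its time translate by $2\pi$, gives the same data on $\{t<0\}\cup\{t>4\pi\}$.

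The next theorem uses the linear version of the data of [KLU]. For an open set $V$ and $f\in C_c^\infty(V)$, let $L_Vf=u|_V$, where $u$ is the retarded solution of $\Box_gu=f$.

**Theorem 3.** *Let $(M_j,g_j)$ be globally hyperbolic. Suppose that the chronological past of some Cauchy surface is $(-\infty,0)\times S_j$ with metric $-dt^2+h_j$, where $(S_j,h_j)$ is a closed Riemannian manifold. Let $V_j\subset M_j$ be connected open sets that meet this region in $(-\infty,0)\times\omega_j$, with $\omega_j\neq\emptyset$. Let $\Phi:V_1\to V_2$ be a diffeomorphism given for $t<0$ by $(t,x)\mapsto(t,\varphi(x))$, where $\varphi:\omega_1\to\omega_2$ is a diffeomorphism. If $L_{V_1}\Phi^*=\Phi^*L_{V_2}$, then $\Phi$ extends to an isometry $I^-(V_1)\to I^-(V_2)$.*

On a cylinder with timelike boundary, the Dirichlet-to-Neumann map is $\Lambda_gf=\partial_\nu u|_{\partial M}$. Here $\Box_gu=0$, $u|_{\partial M}=f\in C_c^\infty(\partial M)$, $u=0$ for $t\ll0$, and $\nu$ is the outward $g$-unit normal.

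**Theorem 4.** *Let $M_j=\mathbb R\times S_j$, where the $S_j$ are compact connected manifolds with the same nonempty boundary. Let $g_j$ be Lorentzian metrics for which $dt$ and $\partial M$ are timelike, with $g_j=-dt^2+h_j(x)$ for $t\le0$. If $\Lambda_{g_1}=\Lambda_{g_2}$, then there is an isometry between the sets $J^-(\partial M)\subset M_j$ that fixes $\partial M$ pointwise.*

Some causal restriction is necessary here; see Oksanen and Sarkkinen [OS]. In Theorems 3 and 4 the early metrics $h_j$ are unknown.

**What is not proved.** Each theorem needs either a known neighbourhood of a Cauchy surface or an ultrastatic era. We do not settle the case where the metric is unknown and time-dependent at all times and only a timelike tube or the lateral boundary is accessible. We prove no stability estimate, and our data are not formally determined, unlike those in [ORS2, FO].

### Method

We take the largest region on which the two operators are equivalent, and suppose that its boundary meets the observation set. We follow a null generator of this boundary into the past, to its endpoint $p$. This ray is achronal, so waves sent along it develop no caustics. Moreover, the unknown set meets $J^-(p)$ only at $p$, so energy estimates localize there. These two facts let us extend the equivalence across $p$.

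Several ideas come from earlier work. Weighted estimates for progressing waves, integrated over the delay, are due to Krishnan, Rakesh and Senapati [KRS], and were developed for metrics in [ORS2]. Section 3 is a local version of that argument, for systems and in a different gauge. Observation time functions and the shortening of rays to avoid cut points come from [KLU]. Maximal common developments come from Choquet-Bruhat and Geroch [CG] and Sbierski [Sb]. Identifying points by matching solutions follows [LLS]. The new step is the causal localization, which removes all hypotheses on the geodesic flow.

## 2. Preliminaries

We use the following standard facts on a globally hyperbolic spacetime; see [BGP, Ch. 3], [O, Chs. 10 and 14] and [BS].

**(F1)** Every point lies on a Cauchy surface. The Cauchy problem for a wave operator has a unique smooth solution, which depends continuously on the data. Uniqueness also holds for distributions. The retarded and advanced Green operators $E^\pm$ are continuous from $C_c^\infty$ to $C^\infty$ and from $\mathcal E'$ to $\mathcal D'$, and $\operatorname{supp}E^\pm f\subset J^\pm(\operatorname{supp}f)$.

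**(F2)** Strong causality holds, and the causal relation is closed. If $K,K'$ are compact and $\Sigma$ is a Cauchy surface, then $J^+(K)\cap J^-(K')$ and $J^+(\Sigma)\cap J^-(K)$ are compact.

**(F3)** If $x\notin I^-(y)$, then any future-directed causal curve from $x$ to $y$ is an unbroken null pregeodesic, with no point conjugate to $x$ before $y$.

**Lemma 2.1.** *Two equivalences from a connected open subset of $M_1$ onto open subsets of $M_2$ are equal if they agree on a nonempty open set.*

*Proof.* In dimension at least three, a conformal map on a connected manifold is determined by its 2-jet at one point [K]. So the two maps $F$ agree. The quotient $\rho=\tilde\theta\theta^{-1}$ then commutes with $P_1$. Comparing first order terms gives $2\nabla^\mu\rho+[X_1^\mu,\rho]=0$. This is a linear ODE along every curve, so $\rho=I$. ∎

Let $P^t$ be the transpose of $P$ for the pairing $\int u^Tv\,dV_g$. It is again a wave operator. Since $F^*dV_{g_2}=c^{d/2}dV_{g_1}$, the involution
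$$(F,\theta)\longmapsto\big(F,\ c^{d/2-1}(\theta^{T})^{-1}\big)\tag{2.1}$$
takes equivalences of $P_1,P_2$ to equivalences of $P_1^t,P_2^t$.

We write $H$ for the Heaviside function, and $\tau(Y)=N^{-1}\operatorname{Re}\operatorname{tr}Y$ for a matrix $Y$.

## 3. Local uniqueness

**Proposition 3.1.** *On an open set $D\subset\mathbb R^d$, let*
$$\mathcal L_j=G_j^{\mu\nu}\partial_\mu\partial_\nu+X_j^\mu\partial_\mu,\qquad j=1,2,$$
*where the $G_j$ are smooth inverse Lorentzian metrics and the $X_j^\mu$ are smooth $N\times N$ matrices. Let $t\in C^\infty(D)$ satisfy $G_1(dt,dt)<0$, and let $t_0\in\mathbb R$. Assume the following, with $k$ ranging over a finite set.*

1. *There are smooth matrix solutions of $\mathcal L_jY_j^\mu=0$ with $\tau(Y_j^\mu)=x^\mu$.*
2. *There are smooth real functions $\phi_j^k$ with nonzero $G_j$-null differentials and $G_1(d\phi_1^k,dt)<0$. There are matrix functions $u_j^k\in C^2(\mathbb R\times D)$ such that*
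$$\mathcal L_j\big(u_j^k(s,\cdot)H(s-\phi_j^k)\big)=0\quad\text{for all }s,$$
*and $\alpha_j^k(x)=u_j^k(\phi_j^k(x),x)$ is invertible.*
3. *There is a constant covector $\omega$ with $G_1(\omega,\omega)=G_2(\omega,\omega)$. At each point, $\omega\otimes\omega$ and the tensors $d\phi_1^k\otimes d\phi_1^k$ span the symmetric 2-tensors.*
4. *There is a compact set $K\subset\{t\le t_0\}$ such that on $\{t\le t_0\}\setminus K$ we have $\mathcal L_1=\mathcal L_2$, $Y_1^\mu=Y_2^\mu$, $\phi_1^k=\phi_2^k$, and $u_1^k=u_2^k$ for $s\ge\phi_1^k$.*

*Then $\mathcal L_1=\mathcal L_2$ on $\{t<t_0\}$.*

*Proof.* Put
$$h=G_1-G_2,\quad b=X_1-X_2,\quad \psi^k=\phi_1^k-\phi_2^k,\quad\beta^k=\alpha_1^k-\alpha_2^k,\quad\eta^\mu=Y_1^\mu-Y_2^\mu.$$
Let $\Box_0=G_1^{\mu\nu}\partial_\mu\partial_\nu$ and $Z^k=G_1(d\phi_1^k,d\,\cdot\,)$. Define
$$\mathcal E=|h|+|b|+\sum_k\big(|\partial\psi^k|+|\Box_0\psi^k|\big),$$
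$$\mathcal R=\sum_k\big(|\partial\psi^k|+|\beta^k|+|Z^k\beta^k|\big)+\sum_\mu|\partial\eta^\mu|.$$
We work on $\{t\le t_0\}$, where both functions vanish outside $K$. Constants are uniform on $K$ and independent of $\lambda$. We prove that
$$\mathcal E\le C\mathcal R,\qquad \int e^{-\lambda t}\mathcal R^2\le \frac C\lambda\int e^{-\lambda t}\mathcal E^2\quad\text{for large }\lambda.\tag{3.1}$$
Together these give $\mathcal E=0$, and hence the proposition.

*The pointwise estimate.* Subtracting the eikonal equations gives $h(d\phi_1^k,d\phi_1^k)=O(|\partial\psi^k|)$. Also $h(\omega,\omega)=0$. So $|h|\le C\mathcal R$ by assumption 3.

Write $\mathcal L\phi$ for the matrix $\mathcal L(\phi I)$. If $d\phi$ is null, then
$$\mathcal L\big(uH(s-\phi)\big)=(\mathcal Lu)H(s-\phi)-\big(2G(d\phi,du)+(\mathcal L\phi)u\big)\delta(s-\phi).$$
Hence assumption 2 gives
$$\mathcal L_ju_j^k=0\ \text{ for }s\ge\phi_j^k,\qquad \mathcal L_j\phi_j^k=-2G_j(d\phi_j^k,d\alpha_j^k)(\alpha_j^k)^{-1}.\tag{3.2}$$
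Subtract the second identity for $j=2$ from that for $j=1$, and use the bound on $h$. We obtain
$$(\Box_0\psi^k)I+b^\mu\partial_\mu\phi_1^k=O(\mathcal R).\tag{3.3}$$
Write $b^\mu=\tau(b^\mu)I+b_0^\mu$. Since $\Box_0\psi^k$ is real, applying $Y\mapsto Y-\tau(Y)I$ to (3.3) gives $b_0^\mu\partial_\mu\phi_1^k=O(\mathcal R)$. Assumption 3 forces the $d\phi_1^k$ to span the cotangent space, so $|b_0|\le C\mathcal R$.

Applying $\tau$ to $\mathcal L_jY_j^\mu=0$ gives $\tau(X_j^\nu\partial_\nu Y_j^\mu)=0$. Subtracting these two identities,
$$\tau(b^\mu)+\tau(b_0^\nu\partial_\nu Y_1^\mu)=-\tau(X_2^\nu\partial_\nu\eta^\mu).$$
Thus $|b|\le C\mathcal R$, and then (3.3) gives $|\Box_0\psi^k|\le C\mathcal R$. This proves the first part of (3.1).

*The energy estimate.* Take gradients, divergences and volumes for the metric with inverse $G_1$, and put $T=-\nabla t$. For a real $C^2$ function $w$, let
$$J[w]=-(Tw)\nabla w+\tfrac12\big(G_1(dw,dw)+w^2\big)T.$$
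For matrix functions, sum over real components. In an orthonormal frame adapted to $T$, one finds
$$dt(J[w])\ge c_0\big(|\partial w|^2+|w|^2\big),\qquad d\phi_1^k(J[w])\ge c_0\big(|Z^kw|^2+|w|^2\big)\tag{3.4}$$
with $c_0>0$. Also $|\operatorname{div}J[w]|\le C(|\Box_0w||\partial w|+|\partial w|^2+|w|^2)$. So if
$$|\Box_0w|\le C(\mathcal E+|\partial w|),\tag{3.5}$$
then for large $\lambda$,
$$\operatorname{div}\big(e^{-\lambda t}J[w]\big)\le e^{-\lambda t}\Big(\frac C\lambda\mathcal E^2-\frac{c_0\lambda}2|\partial w|^2\Big).\tag{3.6}$$

Condition (3.5) holds for $w=\psi^k$ by definition of $\mathcal E$. It holds for $w=\eta^\mu$ because $\mathcal L_1\eta^\mu=-(\mathcal L_1-\mathcal L_2)Y_2^\mu$. Integrate (3.6) over $\{t\le t_0\}$. The only boundary term is on $\{t=t_0\}$, and it is nonnegative by (3.4). Hence
$$\int e^{-\lambda t}\big(|\partial\psi^k|^2+|\partial\eta^\mu|^2\big)\le \frac C{\lambda^2}\int e^{-\lambda t}\mathcal E^2.\tag{3.7}$$

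Now fix $k$ and drop it from the notation. Align the two wavefronts by setting
$$w(s,x)=u_1(s,x)-u_2(s-\psi(x),x),\qquad \phi_1(x)\le s\le s_+,$$
where $s_+>\max_K\phi_1$. Then $w(\phi_1(x),x)=\beta(x)$. Since $s-\psi\ge\phi_2$, (3.2) and the chain rule give
$$\mathcal L_1w=-(\mathcal L_1-\mathcal L_2)u_2+2G_1(d\psi,d_x\partial_su_2)-G_1(d\psi,d\psi)\partial_s^2u_2+(\mathcal L_1\psi)\partial_su_2.$$
On the right, the derivatives of $u_2$ are evaluated at $(s-\psi(x),x)$. Every term is $O(\mathcal E)$, so (3.5) holds uniformly in $s$.

Define $\mathcal J(x)=e^{-\lambda t}\int_{\phi_1(x)}^{s_+}J[w(s,\cdot)](x)\,ds$ near $K$, and extend it by zero. This is a compactly supported $C^1$ vector field on $\{t\le t_0\}$ with $dt(\mathcal J)\ge0$, and
$$\operatorname{div}\mathcal J=\int_{\phi_1}^{s_+}\operatorname{div}\big(e^{-\lambda t}J[w]\big)\,ds-e^{-\lambda t}\,d\phi_1(J[w])\big|_{s=\phi_1}.$$
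Since $Z\phi_1=0$, we have $(Zw)|_{s=\phi_1}=Z\beta$. Integrating, and using (3.4) and (3.6), we get
$$\int e^{-\lambda t}\big(|Z\beta|^2+|\beta|^2\big)\le\frac C\lambda\int e^{-\lambda t}\mathcal E^2.$$
Together with (3.7), this proves the second part of (3.1). ∎

## 4. Progressing waves along an achronal ray

**Proposition 4.1.** *Let $Q_j$ be wave operators on globally hyperbolic spacetimes $M_j$, with advanced Green operators $E_j^-$. Suppose an open set $B\subset M_1$ is identified with an open subset of $M_2$, so that the operators and the time orientations agree on $B$. Let $\gamma_j:[0,\ell_j]\to M_j$, $\ell_j>0$, be past-directed null geodesics with the same initial point $y\in B$ and the same initial velocity. Assume that $p_j=\gamma_j(\ell_j)\notin I^-(y)$ in $M_j$.*

*Then there are neighbourhoods $D_j$ of $p_j$ and finitely many families of matrix-valued sources $f_s^k\in\mathcal E'(B)$, $s\in\mathbb R$, independent of $j$, such that*
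$$E_j^-f_s^k=u_j^k(s,\cdot)\,H(s-\phi_j^k)\quad\text{on }D_j.$$
*Here $\phi_j^k$ is smooth with past-directed null gradient, $u_j^k\in C^2(\mathbb R\times D_j)$, and $u_j^k(\phi_j^k(x),x)$ is invertible. At $p_1$, the tensors $d\phi_1^k\otimes d\phi_1^k$ span the trace-free symmetric 2-tensors.*

*Proof.* **Step 1: geometry of the ray.** Choose $0<r_*<r_1<\min(\ell_1,\ell_2)$ with $\gamma_1([0,r_1])\subset B$. Put $y_*=\gamma_j(r_*)$, $z=\gamma_j(r_1)$ and $\Gamma_j=\gamma_j([r_1,\ell_j])$.

No point of $\Gamma_j$ lies in $I^-(y)$. By (F3), no point of $\Gamma_j$ is conjugate to $y_*$ along $\gamma_j$. By (F3) again, a causal curve from $p_j$ to $z$, continued along $\gamma_j$ to $y$, is an unbroken null pregeodesic. Hence
$$J^+(p_j)\cap J^-(z)=\Gamma_j.$$
By (F2), $\Gamma_j$ therefore has arbitrarily small causally convex neighbourhoods, of the form $I^+(p')\cap I^-(z')$ with $p'\ll p_j$ and $z\ll z'$.

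**Step 2: phases.** The map $(y',\xi)\mapsto(y',\exp_{y'}\xi)$ is injective and nonsingular on the compact set $\{(y_*,(r-r_*)\dot\gamma_j(r_*)):r_1\le r\le\ell_j\}$. So it has a smooth inverse $\xi=\xi_j(y',x)$ near $\{y_*\}\times\Gamma_j$. Put $\sigma_j=\frac12g_j(\xi_j,\xi_j)$. By the first variation formula, $\nabla_{y'}\sigma_j=-\xi_j$, and $\nabla_x\sigma_j$ is the final velocity of the geodesic from $y'$ to $x$.

Take coordinates $y'=(s,\zeta)\in\mathbb R\times\mathbb R^{d-1}$ centred at $y_*$, with $\partial_s$ future timelike. Then $\partial_s\sigma_j<0$ on $\{y_*\}\times\Gamma_j$. By the implicit function theorem, the equation
$$\sigma_j\big((\phi_j^\zeta(x),\zeta),x\big)=0$$
defines a smooth function of $(\zeta,x)$, for small $\zeta$ and for $x$ in a fixed causally convex neighbourhood $\Omega_j$ of $\Gamma_j$.

The gradient of $\phi_j^\zeta$ is past-directed, null, and tangent to the geodesic from $(\phi_j^\zeta(x),\zeta)$ to $x$. In particular, $\phi_j^\zeta$ is nondecreasing along future causal curves in $\Omega_j$. On a fixed neighbourhood of $z$ we have $\phi_1^\zeta=\phi_2^\zeta$, because the geodesics involved stay in $B$.

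A future null geodesic from $p_1$ with direction close to $-\dot\gamma_1(\ell_1)$ passes through a point $(s,\zeta)$ close to $y_*$. It is then tangent to $\nabla\phi_1^\zeta(p_1)$. So as $\zeta$ ranges over any neighbourhood of $0$, the directions of $d\phi_1^\zeta(p_1)$ cover an open set of null directions. Since $d\ge3$, a quadratic form vanishing on such a set is a multiple of $g_1^{-1}$. Thus finitely many arbitrarily small values of $\zeta$ give the spanning property.

**Step 3: beams.** Let $\Pi\subset B$ be a small closed $(d-1)$-disc centred at $z$ and transverse to the ray. Let $\Theta_j^\zeta(r,\cdot)$ be the flow of $\nabla\phi_j^\zeta$, and define $R_j>0$ by $\Theta_j^0(R_j,z)=p_j$. Choose $\epsilon>0$, then $\Pi$, and then $\zeta$ small enough that the following hold.

* $\Theta_j^\zeta$ embeds $[-2\epsilon,R_j+2\epsilon]\times\Pi$ as a tube in $\Omega_j$.
* The parts $|r|\le2\epsilon$ of the two tubes lie in $B$, and the phases and flows agree there.
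* The part $r\ge R_j+\epsilon$ does not meet $J^+(p_j)$.

Fix $\rho\in C_c^\infty(\operatorname{int}\Pi)$ equal to $1$ near $z$. For small $\zeta$, the point $p_j$ lies in the part of the tube where $0<r<R_j+\epsilon$ and $\rho=1$.

Drop $j$ and $\zeta$ from the notation. The operator $[Q,\phi]$ is $2\partial_r$ plus a smooth matrix. So on the tube we can solve
$$[Q,\phi]a_0=0,\quad a_0|_\Pi=\rho I,\qquad [Q,\phi]a_{m+1}=Qa_m,\quad a_{m+1}|_\Pi=0.$$
The $a_m$ vanish near the sides of the tube, and $a_0$ is invertible near $p$. For $|r|\le2\epsilon$ they do not depend on $j$. Put $e_m(s)=s^mH(s)/m!$ and
$$v_s=\sum_{m=0}^na_m\,e_m(s-\phi),\qquad\text{so that}\qquad Qv_s=(Qa_n)\,e_n(s-\phi).$$

Choose $\chi(r)\in C_c^\infty(-2\epsilon,R+2\epsilon)$ equal to $1$ on $[-\epsilon,R+\epsilon]$ and independent of $j$ for $r\le0$. Write $[Q,\chi]v_s=f_s+f_s'$, with $f_s$ supported in $r<0$ and $f_s'$ in $r>0$. Then $f_s\in\mathcal E'(B)$ is independent of $j$. Since $\chi v_s$ has compact support, it equals $E^-Q(\chi v_s)$. Therefore
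$$E^-f_s=\chi v_s-E^-f_s'+w_s,\qquad w_s=-E^-\big(\chi\,(Qa_n)\,e_n(s-\phi)\big).$$
Take a small relatively compact neighbourhood $D$ of $p$ in the tube on which $\chi=1$. By the third property of the tube, we may assume that $E^-f'_s=0$ on $D$ for all $s$.

By (F1), there is $m_0$ such that $E^-$ maps $C^{m_0}$ functions supported in the tube continuously into $C^2(\overline D)$. Take $n=m_0+3$. Then $w_s(x)$ is $C^2$ in $(s,x)$.

Finally, $\operatorname{supp}f_s\subset\Omega\cap\{\phi\le s\}$. Since $\Omega$ is causally convex and $\phi$ is monotone along causal curves, $E^-f_s$ vanishes on $D\cap\{\phi>s\}$. Hence $w_s$ vanishes there too, and by continuity also where $\phi=s$. So
$$u(s,x)=\sum_{m=0}^na_m(x)\frac{(s-\phi(x))^m}{m!}+w_s(x)$$
satisfies $E^-f_s=uH(s-\phi)$ on $D$, and $u|_{s=\phi}=a_0$. ∎

## 5. Proof of Theorem 2

We work with $Q_j=P_j^t$. In this section, equivalences are equivalences of $Q_1$ and $Q_2$ unless stated otherwise.

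### 5.1. The maximal common development

Call an open set $W\subset M_j$ a *development* if it contains $\Sigma_j$ and is causally convex. An inextendible causal curve meets $\Sigma_j$ exactly once, so this is the same as saying that $\Sigma_j$ is a Cauchy surface of $W$. Developments are connected. Unions and finite intersections of developments are developments.

A *common development* is an equivalence from a development in $M_1$ onto an open subset of $M_2$ that equals $(\Phi,I)$ near $\Sigma_1$. Its image is a development, because conformal maps preserve causal curves. One example is the restriction of $(\Phi,I)$ to the domain of dependence of $\Sigma_1$ in $O_1$, which is open by [O, Lemma 14.43].

By Lemma 2.1, two common developments agree where both are defined, and so do their inverses. Their union is therefore a maximal common development
$$(F,\theta):W_1\to W_2.$$
Put $A_j=J^+(\Sigma_j)\setminus W_j$. This set is closed and lies in $I^+(\Sigma_j)$. Causal convexity gives
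$$J^+(A_j)=A_j,\qquad\text{and hence}\qquad I^-(x)\cap A_j=\emptyset\ \text{ for }x\in\overline{W_j}.\tag{5.1}$$
Continuity of $F^{-1}$ gives a second property:
$$\text{if }x_n\in W_1,\ x_n\to x\in A_1\text{ and }F(x_n)\to x',\text{ then }x'\in A_2.\tag{5.2}$$

**Lemma 5.1.** *Let $x_j\in\overline{W_j}\cap A_j$. Let $\Psi$ be a local diffeomorphism with $\Psi(x_1)=x_2$ that maps some future timelike vector at $x_1$ to a future timelike vector. Then $x_1$ has arbitrarily small neighbourhoods $B$ for which $B\cap W_1$ and $\Psi(B)\cap W_2$ are connected.*

*Proof.* Take coordinates centred at $x_1$ with $\partial_0$ future timelike for both $g_1$ and $\Psi^*g_2$. Let $B=\{|x^0|<\delta,\ |x'|<\delta'\}$, with first $\delta$ and then $\delta'$ small. The disc $B\cap\{x^0=-\delta/2\}$ lies in $I^-(x_1)\cap I^+(\Sigma_1)$, hence in $W_1$. By (5.1), $W_1$ meets each vertical segment of $B$ in an interval, and this interval meets the disc. So $B\cap W_1$ is connected. The same argument applies in $M_2$. ∎

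Say that an embedding $\Psi:B\to M_2$ of an open set *matches* $F$ if
$$\Psi=F\text{ on }B\cap W_1,\qquad\Psi(B)\cap W_2=F(B\cap W_1).$$
This property passes to open subsets of $B$.

Call $p\in A_1$ *minimal* if $J^-(p)\cap A_1=\{p\}$. In that case, for every neighbourhood $B$ of $p$,
$$J^-(p^+)\cap A_1\subset B\quad\text{for all }p^+\gg p\text{ close enough to }p.\tag{5.3}$$
Indeed, by (F2) these sets are compact, and they decrease to $\{p\}$ as $p^+$ descends to $p$ along a timelike curve.

**Lemma 5.2.** *Let $p\in A_1$ be minimal. There is no equivalence $(\Psi,\vartheta)$ on a neighbourhood $B$ of $p$ such that $\Psi$ matches $F$ and $\vartheta=\theta$ on $B\cap W_1$.*

*Proof.* Otherwise the two equivalences glue to an equivalence $W_1\cup B\to W_2\cup\Psi(B)$. Take $p^+$ as in (5.3). Then $W_1\cup\big(I^-(p^+)\cap I^+(\Sigma_1)\big)$ is a development. It lies in $W_1\cup B$ and contains $p$, which contradicts maximality. ∎

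### 5.2. The maximal common development contains $O_1$

Let $O'$ be the component of $O_1\cap W_1$ that contains $\Sigma_1$. By Lemma 2.1, $(F,\theta)=(\Phi,I)$ on $O'$. We claim that $O'=O_1$.

Suppose not. Since $O_1$ is connected, there is a point $y\in O_1\cap\partial O'$, and $y\notin W_1$. After reversing time if necessary, $y\in A_1$. Then $\Phi(y)\in\overline{W_2}\cap A_2$ by (5.2).

Apply Lemma 5.1 to $\Phi$, and then Lemma 2.1 to $\Phi$ and to $\Phi^{-1}$. We obtain a neighbourhood $B\subset O_1\cap I^+(\Sigma_1)$ of $y$, with $\Phi(B)\subset I^+(\Sigma_2)$, on which $\Phi$ matches $F$. Also $\theta=I$ on $B\cap W_1$. From now on we identify $B$ with $\Phi(B)$.

**Step 1: the Green operators agree.** Let $E_j^-$ be the advanced Green operator of $Q_j$. We claim that
$$E_1^-f=\mathcal FE_2^-f\quad\text{on }W_1,\qquad f\in\mathcal E'(B).\tag{5.4}$$
By density, we may take $f$ smooth. Put $v_j=E_j^-f$. Let $P_ju_j=0$, with the same Cauchy data on $\Sigma_1\cong\Sigma_2$. The hypothesis of the theorem gives $u_1=u_2$ on $B$, so $\int u_j^Tf\,dV$ is independent of $j$.

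The support of $v_j$ meets $J^+(\Sigma_j)$ in a compact set. Green's formula on $J^+(\Sigma_j)$ therefore writes this integral as a nondegenerate pairing of the Cauchy data of $u_j$ and $v_j$. The pairing is the same for both $j$, and the data of $u_j$ are arbitrary. So $v_1$ and $v_2$ have the same Cauchy data.

Because $\Phi$ matches $F$, we have $Q_1\mathcal Fv_2=c\,\mathcal Ff=f$ on $W_1$. Uniqueness for the Cauchy problem in $W_1$ gives (5.4).

**Step 2: a minimal point.** By Lemma 5.2 applied to $(\Phi,I)$, the point $y$ is not minimal. So some point of $A_1\setminus\{y\}$ lies in $J^-(y)$. By (5.1) and (F3), it lies on a past-directed null geodesic $\gamma_1$ with $\gamma_1(0)=y$.

This geodesic eventually crosses $\Sigma_1$, and $A_1$ is closed. Let $\ell_1>0$ be the largest parameter for which $p_1=\gamma_1(\ell_1)$ lies in $A_1$. By (5.1), $p_1\notin I^-(y)$.

The point $p_1$ is minimal. To see this, suppose $p'\in J^-(p_1)\cap A_1$ and $p'\ne p_1$. Then $p'\notin I^-(y)$. So a causal curve from $p'$ to $p_1$, continued along $\gamma_1$ to $y$, is an unbroken null pregeodesic. This gives $p'=\gamma_1(r)$ with $r>\ell_1$, a contradiction.

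**Step 3: the corresponding point of $M_2$.** Let $\gamma_2$ be the geodesic in $M_2$ with the same initial data as $\gamma_1$. Choose $y_n\in B\cap W_1$ tending to $y$, and null vectors $\xi_n$ at $y_n$ tending to $\dot\gamma_1(0)$. For large $n$, the segment $\exp_{y_n}(r\xi_n)$, $0\le r\le\ell_1$, lies in $I^+(\Sigma_1)$, and hence in $W_1$ by (5.1). Its endpoint $x_n$ tends to $p_1$.

The map $F$ sends this segment to a null pregeodesic in $I^+(\Sigma_2)$. So $F(x_n)=\exp^{M_2}_{y_n}(r_n\xi_n)$ for some $r_n>0$. The $r_n$ are bounded away from zero, because $F$ is the identity on $B\cap W_1$. Choose $R$ with $\gamma_2(R)\in I^-(\Sigma_2)$. Then $r_n<R$ for large $n$.

Passing to a subsequence, $r_n\to\ell_2>0$ and
$$x_n\to p_1,\qquad F(x_n)\to p_2:=\gamma_2(\ell_2).$$
By (5.2), $p_2\in A_2$. By (5.1), $p_2\notin I^-(y)$ in $M_2$. Thus Proposition 4.1 applies to $\gamma_1$ and $\gamma_2$.

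**Step 4: a common gauge.** Transferring Cauchy data by $\Phi$ gives a linear bijection $U_2\mapsto U_1$ between global matrix solutions of $Q_2U_2=0$ and of $Q_1U_1=0$. Corresponding solutions satisfy $U_1=\mathcal FU_2$ on $W_1$.

We choose corresponding solutions $U_j,U_j^0,\dots,U_j^{d-1}$ with two properties, for both $j$. First, $U_j(p_j)$ is invertible. Second, with $Y_j^\mu=U_j^{-1}U_j^\mu$, the map
$$\kappa_j=\big(\tau(Y_j^\mu)\big)_{\mu=0}^{d-1}$$
is a chart near $p_j$.

Such a choice exists. By (F1), the 1-jet of a solution at a point can be prescribed freely. So each condition can be met for $j=1$, and can be met for $j=2$. On the real line joining two such choices, both relevant determinants are nonzero polynomials, so a generic point of the line works for both $j$. We apply this first to $U_j$ and then to the $U_j^\mu$.

If $x\in W_1$ is near $p_1$ and $F(x)$ is near $p_2$, then $Y_1^\mu(x)=Y_2^\mu(F(x))$. Taking $x=x_n$ gives $\kappa_1(p_1)=\kappa_2(p_2)$. Restrict the charts to neighbourhoods $B_j$ of $p_j$ with the same image, and put $\Psi=\kappa_2^{-1}\circ\kappa_1$. Then
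$$\mathcal Z=\{x\in W_1\cap B_1:F(x)\in B_2\}=\{x\in W_1\cap B_1:F(x)=\Psi(x)\}$$
is open and closed in $W_1\cap B_1$. In the same way, $F(\mathcal Z)$ is open and closed in $W_2\cap B_2$.

We have $x_n\in\mathcal Z$ for large $n$. By continuity, $d\Psi(p_1)$ is conformal and preserves time orientation. Lemma 5.1 now gives a neighbourhood $B'\subset I^+(\Sigma_1)$ of $p_1$ on which $\Psi$ matches $F$. We shrink $B'$ freely below.

Identify $B'$ and $\Psi(B')$ with a subset of $\mathbb R^d$ through the charts. Choose a constant covector $\omega$ that is timelike for both metrics, and put
$$\mathcal L_j=|g_j^{-1}(\omega,\omega)|^{-1}\,U_j^{-1}\circ Q_j\circ U_j.$$
These operators annihilate constants, so they have the form required in Proposition 3.1, with $G_j(\omega,\omega)=-1$. They also satisfy $\mathcal L_jY_j^\mu=0$ and $\tau(Y_j^\mu)=x^\mu$. On $B'\cap W_1$ we have $\mathcal L_1=\mathcal L_2$ and $Y_1^\mu=Y_2^\mu$.

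**Step 5: crossing the minimal point.** Take the waves of Proposition 4.1, and replace $u_j^k$ by $U_j^{-1}u_j^k$. They solve the homogeneous equations near $p_j$, because the sources $f_s^k$ are supported in the part $r\le-\epsilon$ of the tubes. By (5.4),
$$u_1^k(s,\cdot)H(s-\phi_1^k)=u_2^k(s,\cdot)H(s-\phi_2^k)\quad\text{on }B'\cap W_1,\text{ for every }s.$$
The amplitudes are invertible at the fronts. It follows that on $B'\cap W_1$ we have $\phi_1^k=\phi_2^k$, and $u_1^k=u_2^k$ for $s\ge\phi_1^k$. Since $\omega\otimes\omega$ has nonzero trace, the spanning condition of Proposition 3.1 holds near $p_1$.

It remains to choose $D$, $t$ and $K$. By strong causality, we may assume that causal curves with endpoints in $B'$ stay in a convex normal neighbourhood of $p_1$. By (5.3), there is $p^+\in B'\cap I^+(p_1)$ with $J^-(p^+)\cap A_1\subset B'$. Put
$$D=B'\cap I^-(p^+),\qquad t(x)=g_1\big(\exp_{p^+}^{-1}x,\exp_{p^+}^{-1}x\big),\qquad t_0=t(p_1)/2<0.$$
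By the Gauss lemma, $\nabla t$ is past-directed and timelike on $D$. Hence $G_1(d\phi_1^k,dt)<0$. The set
$$K=A_1\cap J^-(p^+)\cap\{t\le t_0\}$$
is a compact subset of $D$, and all other points of $D\cap\{t\le t_0\}$ lie in $W_1$.

All the assumptions of Proposition 3.1 now hold. Since $t(p_1)<t_0$, we get $\mathcal L_1=\mathcal L_2$ near $p_1$. This says that
$$\big(\Psi,\ U_1(U_2\circ\Psi)^{-1}\big)$$
is an equivalence near $p_1$. It agrees with $(F,\theta)$ on $W_1$, and $\Psi$ matches $F$. This contradicts Lemma 5.2. Hence $O'=O_1$.

### 5.3. Conclusion

We have shown that $O_j\subset W_j$ and that $(F,\theta)=(\Phi,I)$ on $O_1$. The $W_j$ are causally convex and $F$ preserves timelike curves, so $F$ maps $\widehat O_1$ onto $\widehat O_2$. Applying (2.1) gives the required equivalence of $P_1$ and $P_2$.

Now suppose $P_j=\Box_{g_j}$. Then $\theta=\mathcal F1$ solves $\Box_{g_1}\theta=0$ on $W_1$ and equals $1$ near $\Sigma_1$. So $\theta=1$. The same argument for the transposed equivalence gives $c^{d/2-1}=1$. Since $d\ge3$, we get $c=1$. ∎

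## 6. Proofs of Theorems 1, 3 and 4

### Proof of Theorem 1

Let $O=M\setminus K$. Choose a $g_1$-Cauchy surface $\Sigma$ with $K$ in its chronological future.

We first check that $\Sigma$ is also a Cauchy surface for $g_2$. An inextendible $g_2$-causal curve that misses $K$ is $g_1$-causal, so it meets $\Sigma$. If it meets $K$, then by strong causality it has a first point in $K$. Before that point it is $g_1$-causal and past inextendible, so again it meets $\Sigma$. It can cross $\Sigma$ only from the past side to the future side, so it meets $\Sigma$ exactly once.

Let $P_1u_1=0$ on $M$. Inside $K$, replace $u_1$ by a solution for $P_2$ with the same Cauchy data on $\partial K$. The resulting function $u_2$ solves $P_2u_2=0$ in distributions. It is smooth near $\Sigma$, hence everywhere by (F1). By symmetry, $\mathcal C(P_1,O)=\mathcal C(P_2,O)$.

Inextendible timelike curves leave $K$ in both directions, so $\widehat O=M$ for both metrics. Theorem 2 gives (a) and the first assertion of (b).

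If $g_1=g_2$, then $F$ is a conformal map equal to the identity on $O$, so $F=\mathrm{id}$. If also $X_1=X_2$, then $2\nabla^\mu\theta+[X_1^\mu,\theta]=0$. As in Lemma 2.1, this gives $\theta=I$, and hence $q_1=q_2$. ∎

### Proof of Theorem 3

Identify $V_1$ and $V_2$ by $\Phi$, and call this set $V$. For $v\in C_c^\infty(V)$ we have $L_V\Box_{g_1}v=v$. Applying $\Box_{g_2}$ gives $\Box_{g_1}v=\Box_{g_2}v$. So $\Phi$ is an isometry. It preserves time orientation because $V$ is connected.

We use the following theorem of Helin, Lassas, Oksanen and Saksala [HLOS], in the form given in [SS, Theorem 1.1]. Let $\varphi:\omega_1\to\omega_2$ be a diffeomorphism between nonempty open subsets of complete connected Riemannian manifolds. If it intertwines the source-to-solution maps of the wave equations on $(0,\infty)\times\omega_j$, then it extends to an isometry of the manifolds.

The hypothesis holds here, because any finite time interval can be translated into $\{t<0\}$. So we may identify $(S_1,h_1)=(S_2,h_2)=(S,h)$ and $\omega_1=\omega_2=\omega$. Then $\Phi$ extends to an isometry between the connected sets $O_j=V_j\cup\{t<0\}$. Let $\Sigma=\{t=-1\}$.

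For $f\in C_c^\infty((-\infty,-1)\times\omega)$, the two retarded solutions agree on $O$. Hence the homogeneous solutions having the same Cauchy data as these on $\Sigma$ also agree on $O$.

These Cauchy data are dense in $C^\infty(S)^2$. Indeed, by Green's formula, a functional annihilating them defines a distribution solution $v$ of the ultrastatic wave equation on $\mathbb R\times S$ that vanishes on $(-\infty,-1)\times\omega$. After mollification in $t$,
$$v=c_0+c_1t+\sum_{\lambda\ne0}e^{i\lambda t}v_\lambda,\qquad-\Delta_hv_\lambda=\lambda^2v_\lambda,$$
and the series converges uniformly. Vanishing on a half-line gives $c_1=0$. Time averages then give $c_0=0$ and $v_\lambda|_\omega=0$. By elliptic unique continuation, $v_\lambda=0$. So the functional is zero.

By continuous dependence, any two solutions with the same Cauchy data on $\Sigma$ agree on $O$. Theorem 2 therefore applies. Since $I^+(O_j)=M_j$, we have $I^-(V_j)\subset\widehat O_j$, and the isometry maps $I^-(V_1)$ onto $I^-(V_2)$. ∎

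### Proof of Theorem 4

*Boundary jets.* We repeat the computation of Lee and Uhlmann [LU]; see Stefanov and Yang [SY] for the Lorentzian setting. In boundary normal coordinates, $g=dr^2+k_r$ and
$$\Box_g=\partial_r^2+\tfrac12(\operatorname{tr}_k\partial_rk)\,\partial_r+\Box_{k_r}.$$
Boundary covectors $\xi$ near $dt$ are timelike for both metrics. Microlocally near such a covector, and between small neighbourhoods of a boundary point, $-\Lambda_g$ is pseudodifferential [SY]. It is the value at $r=0$ of the outgoing solution $\mathcal B$ of
$$\mathcal B^2+\partial_r\mathcal B+\tfrac12(\operatorname{tr}_k\partial_rk)\,\mathcal B+\Box_{k_r}=0$$
modulo smoothing operators. Write the symbol of $\mathcal B$ as $\sum_{m\ge0}b_{1-m}$. Then $b_1^2=k^{-1}(\xi,\xi)$, and induction gives, for $m\ge1$,
$$b_{1-m}=(-2b_1)^{1-m}\,\frac{\big(\partial_r^mk-(\operatorname{tr}_k\partial_r^mk)\,k\big)(\xi^\sharp,\xi^\sharp)}{4\,k^{-1}(\xi,\xi)}+T_{m-1}.$$
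Here $T_{m-1}$ involves at most $m-1$ normal derivatives of $k$.

Thus $\Lambda_g$ determines $k$ at $r=0$, and then successively the tensors $\partial_r^mk-(\operatorname{tr}_k\partial_r^mk)k$. The trace of this tensor is $(2-d)\operatorname{tr}_k\partial_r^mk$, so $\partial_r^mk$ is determined. Hence $g_1$ and $g_2$ have the same boundary jets in their boundary normal coordinates.

*A common exterior.* Let $\widetilde S_1$ be the double of $S_1$. Extend the lapse, shift and spatial metric of $g_1$ to $\widetilde M_1=\mathbb R\times\widetilde S_1$, so that $dt$ is timelike and the metric is ultrastatic for $t\le-1$. The set $V=\widetilde M_1\setminus M_1$ is connected. Glue $\overline V$ to $M_2$ using boundary normal coordinates. Since the jets agree, this gives a smooth spacetime $\widetilde M_2$, ultrastatic for $t<-1$.

On $\widetilde M_j$, the function $t$ is continuous and proper. It is smooth up to $\partial M$ from each side, with timelike differential. So on each compact slab it increases at a uniformly positive rate along future causal curves parametrized by an auxiliary Riemannian arclength. Each level set is therefore met exactly once by every inextendible causal curve, and $\widetilde M_j$ is globally hyperbolic.

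*Equality of the data.* Let $f\in C_c^\infty(V)$, and let $u_1$ be its retarded solution on $\widetilde M_1$. Solve the forward Dirichlet problem on $M_2$ with boundary value $u_1|_{\partial M}$. The identity $\Lambda_{g_1}=\Lambda_{g_2}$ applies to this boundary value, since by causality we may cut it off at arbitrarily late times. So the normal derivatives agree, and the solution on $M_2$ glues with $u_1|_V$ to give the retarded solution on $\widetilde M_2$.

The two maps $L_V$ are therefore equal. Theorem 3, with $t$ replaced by $t+2$, gives an isometry between the sets $I^-(V)\subset\widetilde M_j$ that is the identity on $\overline V$. Since $\partial M$ is timelike, $I^-(V)\cap M_j$ is the causal past of $\partial M$ in $M_j$. Restricting the isometry to this set proves the theorem. ∎

## References

[A] S. Alinhac, *Non-unicité du problème de Cauchy*, Ann. of Math. 117 (1983).

[AFO1] S. Alexakis, A. Feizmohammadi, L. Oksanen, *Lorentzian Calderón problem under curvature bounds*, Invent. Math. 229 (2022).

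[AFO2] S. Alexakis, A. Feizmohammadi, L. Oksanen, *Lorentzian Calderón problem near the Minkowski geometry*, arXiv:2112.01663.

[BGP] C. Bär, N. Ginoux, F. Pfäffle, *Wave Equations on Lorentzian Manifolds and Quantization*, EMS, 2007.

[BK] M. Belishev, Y. Kurylev, *To the reconstruction of a Riemannian manifold via its spectral data (BC-method)*, Comm. PDE 17 (1992).

[BS] A. Bernal, M. Sánchez, *Smoothness of time functions and the metric splitting of globally hyperbolic spacetimes*, Comm. Math. Phys. 257 (2005).

[CG] Y. Choquet-Bruhat, R. Geroch, *Global aspects of the Cauchy problem in general relativity*, Comm. Math. Phys. 14 (1969).

[E] G. Eskin, *Inverse hyperbolic problems with time-dependent coefficients*, Comm. PDE 32 (2007).

[FO] S. Filippas, L. Oksanen, *Stability for a formally determined Lorentzian inverse problem*, arXiv:2610.10413.

[GO] S. Gomes, L. Oksanen, *The Lorentzian Calderón problem on vector bundles*, arXiv:2512.19601.

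[HLOS] T. Helin, M. Lassas, L. Oksanen, T. Saksala, *Correlation based passive imaging with a white noise source*, J. Math. Pures Appl. 116 (2018).

[K] S. Kobayashi, *Transformation Groups in Differential Geometry*, Springer, 1972.

[KLU] Y. Kurylev, M. Lassas, G. Uhlmann, *Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations*, Invent. Math. 212 (2018).

[KRS] V. Krishnan, Rakesh, S. Senapati, *Stability for a formally determined inverse problem for a hyperbolic PDE with space and time dependent coefficients*, SIAM J. Math. Anal. 53 (2021); *Point sources and stability for an inverse problem for a hyperbolic PDE with space and time dependent coefficients*, J. Differential Equations 342 (2023).

[LLS] M. Lassas, T. Liimatainen, M. Salo, *The Poisson embedding approach to the Calderón problem*, Math. Ann. 377 (2020).

[LU] J. Lee, G. Uhlmann, *Determining anisotropic real-analytic conductivities by boundary measurements*, Comm. Pure Appl. Math. 42 (1989).

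[O] B. O'Neill, *Semi-Riemannian Geometry*, Academic Press, 1983.

[ORS1] L. Oksanen, Rakesh, M. Salo, *Rigidity in the Lorentzian Calderón problem with formally determined data*, arXiv:2409.18604.

[ORS2] L. Oksanen, Rakesh, M. Salo, *Semiglobal uniqueness for the Lorentzian Calderón problem*, arXiv:2608.13116.

[OS] L. Oksanen, M. Sarkkinen, *Counterexamples to the Lorentzian Calderón problem*, arXiv:2604.20320.

[Sb] J. Sbierski, *On the existence of a maximal Cauchy development for the Einstein equations: a dezornification*, Ann. Henri Poincaré 17 (2016).

[SS] T. Saksala, A. Shedlock, *An inverse problem for symmetric hyperbolic partial differential operators on complete Riemannian manifolds*, arXiv:2503.14676.

[SY] P. Stefanov, Y. Yang, *The inverse problem for the Dirichlet-to-Neumann map on Lorentzian manifolds*, Anal. PDE 11 (2018).

[T] D. Tataru, *Unique continuation for solutions to PDE's; between Hörmander's theorem and Holmgren's theorem*, Comm. PDE 20 (1995).
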